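# A short proof of uniform exponential growth for groups acting on CAT(0) cube complexes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gupta, Jankiewicz and Ng proved that a finitely generated group acting without a global fixed point on a CAT(0) square complex either stabilizes a line or a flat, or has exponential growth rate at least $2^{1/600}$. Their proof builds on a theorem of Kar and Sageev. We give a short direct proof that replaces both arguments and improves the constant to $2^{1/64}$. The same proof works in every finite dimension.

## 1. Introduction

Let $G$ be a group with a finite generating set $S$. Let $B_n$ be the set of products of at most $n$ elements of $S\cup S^{-1}$. Put
$$w(G,S)=\lim_{n\to\infty}|B_n|^{1/n},\qquad w(G)=\inf_S w(G,S).$$
Actions on cube complexes are by cubical automorphisms. They need not be proper or faithful, and complexes need not be locally finite.

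### Previous results

Kar and Sageev [KS] proved that a finite set of *hyperbolic* automorphisms of a CAT(0) square complex either preserves a line or a plane, or admits two words of length at most 10 that freely generate a free semigroup. Gupta, Jankiewicz and Ng extended this to arbitrary generators.

**Theorem A** [GJN]. *Let $G$ be a finitely generated group acting without a global fixed point on a CAT(0) square complex $X$. Then either $w(G)\ge 2^{1/600}$, or $G$ stabilizes a flat or a line in $X$.*

The proof in [GJN] is the only one I know of. It has three layers:

1. The theorem of [KS]. Its proof is a case analysis of hyperplanes that are skewered by, parallel to, or peripheral to an axis, together with a classification of parallel sets.
2. The construction of a short hyperbolic element, using hulls of fixed sets, the Helly property and a finite Burnside group.
3. A comparison of the flats preserved by three nested sets of conjugates.

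Kar and Sageev expected a bound depending only on the dimension for free actions in all dimensions; see also [Ha, §6]. Jankiewicz [Ja] obtained a partial result for pairs of hyperbolic elements. Uniform exponential growth in higher dimensions was known under extra hypotheses, such as isolated flats [GJN, Theorem B] or suitable hierarchically hyperbolic structures [ANS]. It fails for proper actions in infinite dimension, by work of Sauer and Schesler [SS].

### What is new

**Main Theorem.** *Let $d\ge2$ and $L=d^2(d+1)(d+3)+4$. Let a group $G$ with a finite generating set $S$ act on a CAT(0) cube complex $X$ of dimension at most $d$. Then at least one of the following holds.*

1. *Two elements of $B_L$ freely generate a free semigroup.*
2. *$G$ preserves an isometrically embedded Euclidean space $\mathbb E^n\subseteq X$, with $0\le n\le d$. This space is fixed pointwise by a normal subgroup $N$ such that $G/N$ is virtually abelian.*

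**Deduction of Theorem A.** For $d=2$ we have $L=64$. If $G$ stabilizes no point, line or plane, then the first alternative holds for every $S$. Hence $|B_{64n}|\ge 2^n$ for all $n$, and $w(G)\ge2^{1/64}>2^{1/600}$. ∎

Our proof uses no result of [KS], [Ja] or [GJN], and it does not distinguish elliptic from hyperbolic generators. To my knowledge the Main Theorem is new for $d\ge3$. It confirms the expectation of Kar and Sageev (Section 5).

The idea is to consider the set $\mathcal E$ of halfspaces skewered by short elements. Translating such a halfspace by a generator seems to require a longer skewering element. We show that, unless there is a short free semigroup, the length can be brought back down. Thus $\mathcal E$ is $G$-invariant (Section 3). It is also a finite union of chains, and measuring translation along these chains produces the flat (Section 4).

**Borrowed ideas.** Lemma 2 is a version of the "all or nothing" lemma of [KS], which has a higher-dimensional form in [Ja]. Flipping halfspaces comes from [CS], and it is combined with Ramsey's theorem and ping-pong in [KS]. The orbit-counting step in Lemma 3 is standard and is used similarly in [ANS]. The signed count in Section 4 is the transfer character of [Co] and of Caprace's appendix to [CFI]. We prove everything we need about these. The main new steps are the connectedness argument in Lemma 3 and its use in Proposition 4.

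## 2. Preliminaries

Each hyperplane partitions the vertex set $V$ of $X$ into two nonempty *halfspaces* $h$ and $h^*$. A halfspace $h$ *cuts* a set of vertices if the set meets both $h$ and $h^*$. Halfspaces $h,k$ *cross* if $h\cap k$, $h\cap k^*$, $h^*\cap k$ and $h^*\cap k^*$ are all nonempty.

We use four standard facts. The last two enter the proof of the Main Theorem only in its final step.

- **(P1)** The number of halfspaces containing a vertex $y$ but not a vertex $x$ equals their distance $\operatorname{dist}(x,y)$ in the 1-skeleton [Sa]. In particular, only finitely many halfspaces cut a given finite set.
- **(P2)** No $d+1$ halfspaces cross pairwise [Sa].
- **(P3)** With its CAT(0) metric, $X$ is complete [BH, I.7], and the inclusion $(V,\operatorname{dist})\to X$ is a quasi-isometry [CS, §2]. A group with a bounded orbit has a nonempty closed convex fixed set [BH, II.2.8]. Every automorphism is semisimple [Br], as is its restriction to any nonempty invariant closed convex set [BH, II.6.2].
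- **(P4)** (Flat Torus Theorem [BH, II.7.2].) A finitely generated virtually abelian group acting properly by semisimple isometries on a complete CAT(0) space preserves an isometrically embedded $\mathbb E^n$ for some $n\ge0$.

If $gh\subsetneq h$, the halfspaces $g^nh$ decrease strictly with $n$. Only finitely many of them separate two given vertices, so
$$\bigcap_{n\ge0}g^nh=\varnothing,\qquad \bigcup_{n\le0}g^nh=V. \tag{1}$$

Say that $g$ **skewers** $h$ if, for each vertex $x$, we have $g^nx\in h$ and $g^{-n}x\notin h$ for all large $n$. In that case $g^{-1}$ skewers $h^*$.

**Lemma 1.** *If $g^ph\subsetneq h$ for some $p\ge1$, then $g$ skewers $h$. Conversely, if $g$ skewers $h$, then $g^ph\subsetneq h$ for some $1\le p\le d$.*

*Proof.* The first claim follows by applying (1), for $g^p$, to the vertices $x,gx,\dots,g^{p-1}x$.

For the converse, apply (P2) to $h,gh,\dots,g^dh$. This gives $1\le p\le d$ such that $h$ and $g^ph$ do not cross. Fix a vertex $x$. For large $n$, both halfspaces contain $g^nx$ and both omit $g^{-n}x$. If $j$ is the least integer with $g^jx\in h$, then $g^jx\in h\setminus g^ph$. So three of the four intersections are nonempty, and the remaining one, $g^ph\setminus h$, must be empty. ∎

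## 3. The halfspaces skewered by short elements form an invariant set

Put $r=\binom{d+2}{2}-1$ and $M=2rd+2$. Then $L=2rd(d+1)+4$, so
$$L\ge 2rd^2+M\qquad\text{and}\qquad L\ge 4r+2M .$$
For square complexes, $r=5$, $M=22$ and $L=64$.

By (P2) and the Ramsey bound $R(3,d+1)\le\binom{d+2}{2}$ of [ES], any $r+1$ halfspaces include three of which no two cross.

Suppose that $uh$ and $vh$ are disjoint subsets of a halfspace $h$. Then $u,v$ freely generate a free semigroup. Indeed, cancel the common prefix of two distinct positive words. Either the remaining words start with different letters and send $h$ to disjoint sets, or one is empty and the other sends $h$ to a proper subset.

In Sections 3 and 4 we may therefore assume the following, and we prove the second alternative of the Main Theorem.

> **(∗)** If $h$ is a halfspace, $u,v\in B_L$ and $uh,vh\subseteq h$, then $uh\cap vh\ne\varnothing$.

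Fix a vertex $o$ and define
$$F=B_r\,o,\qquad \mathcal E=\{h : \text{some element of } B_{2r}\text{ skewers } h\}.$$

**Lemma 2.** *Let $a\in B_M$ and $ah\subsetneq h$. If $c\in B_{2r}$ skewers $h$, then $c$ skewers $a^nh$ for all $n\in\mathbb Z$.*

*Proof.* It suffices to show that $c$ skewers $k=ah$. Induction then gives all $n>0$, and replacing $(a,c,h)$ by $(a^{-1},c^{-1},h^*)$ gives all $n<0$.

By Lemma 1, some $b=c^p$ with $1\le p\le d$ satisfies $bh\subsetneq h$. By (P2), there is $1\le j\le d$ such that $k$ and $b^jk$ do not cross. Both lie in $h$, so their complements meet. They meet each other by (∗), since $a,b^ja\in B_{2rd^2+M}$. Hence one contains the other.

If $k\subseteq b^jk$, then $k\subseteq b^{jn}k\subseteq b^{jn}h$ for all $n\ge0$, contradicting (1). So $b^jk\subsetneq k$, and $c$ skewers $k$ by Lemma 1. ∎

**Lemma 3.** *Let $T\subseteq B_M$, and let $h$ be a halfspace with infinite $G$-orbit. Suppose that one member of the orbit $\langle T\rangle h$ is disjoint from $F$ and another contains $F$. Then $\langle T\rangle h$ meets $\mathcal E$.*

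*Proof.* Suppose not. Call a halfspace $k$ *small* if $B_rk$ includes three pairwise disjoint halfspaces, and *large* if $k^*$ is small.

We first show that every $k\in\langle T\rangle h$ is small or large. Since $Gk$ is infinite, the sets $B_nk$ grow strictly with $n$, so $|B_rk|\ge r+1$. Thus $B_rk$ has three distinct members $k_1,k_2,k_3$, no two of which cross. None contains another, since otherwise an element of $B_{2r}$ would skewer $k$. So each pair is disjoint or has disjoint complements. Two different pairs cannot be of opposite kinds: for example, $k_1\cap k_2=\varnothing=k_2^*\cap k_3^*$ would give $k_1\subseteq k_2^*\subseteq k_3$. Hence $k$ is small or large.

If $k\supseteq F$, then every member of $B_rk$ contains $o$, so $k$ is not small. Likewise, a halfspace disjoint from $F$ is not large. The orbit $\langle T\rangle h$ therefore has a member that is small and a member that is not. Walking from the first to the second by elements of $T\cup T^{-1}$, we find a small $k$ and an element $t\in T\cup T^{-1}$ such that $tk$ is large.

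Since $tk$ is large, there are $f_1,f_2\in B_r$ with $f_1tk^*\cap f_2tk^*=\varnothing$. So $f=(f_2t)^{-1}f_1t\in B_{2r+2M}$ satisfies $fk^*\subseteq k$.

Since $k$ is small, there are $g_1,g_2,g_3\in B_r$ with $g_1k,g_2k,g_3k$ pairwise disjoint. So $g_3^{-1}g_1k$ and $g_3^{-1}g_2k$ are disjoint subsets of $k^*$.

The elements $fg_3^{-1}g_1$ and $fg_3^{-1}g_2$ of $B_{4r+2M}$ thus send $k$ to disjoint subsets of $k$. This contradicts (∗). ∎

**Proposition 4.** *The set $\mathcal E$ is $G$-invariant.*

*Proof.* Let $h\in\mathcal E$ and $s\in S\cup S^{-1}$, and put $k=sh$. Choose $c\in B_{2r}$ and $1\le p\le d$ with $c^ph\subsetneq h$. Then $a=sc^ps^{-1}$ lies in $B_M$ and satisfies $ak\subsetneq k$.

The orbit $\langle a\rangle k$ is infinite. By (1), it has a member disjoint from the finite set $F$ and a member containing $F$. Lemma 3 with $T=\{a\}$ gives $a^nk\in\mathcal E$ for some $n$. Lemma 2, applied to $a^nk$, gives $k\in\mathcal E$. ∎

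## 4. The invariant flat

A *chain* will mean a set $\{g^nh:n\in\mathbb Z\}$, where $h\in\mathcal E$, $g\in G$ and $gh\subsetneq h$. Under inclusion, each chain is ordered like $\mathbb Z$. By Proposition 4, chains are subsets of $\mathcal E$, and $G$ permutes them.

### Step 1. The set $\mathcal E$ is a finite union of chains

If $c$ skewers $h$, then some $c^nh$ contains $co$ but not $o$. By (P1), the halfspaces skewered by a given $c\in B_{2r}$ therefore form finitely many $\langle c\rangle$-orbits. By Lemma 1, each of these orbits is a union of at most $d$ chains. Since $B_{2r}$ is finite,
$$\mathcal E=C_1\cup\dots\cup C_m$$
for some chains $C_i$. We allow $m=0$.

### Step 2. A virtually abelian quotient

The *span* of a chain $C$ is the set of halfspaces that contain some member of $C$ and are contained in some member of $C$.

There are only finitely many spans. Indeed, let $C=\{g^nh\}$ be a chain. Some $C_i$ includes $g^nh$ for infinitely many $n>0$, and some $C_j$ includes $g^nh$ for infinitely many $n<0$. A halfspace contains a member of $C$ if and only if it contains a member of $C_i$. It is contained in a member of $C$ if and only if it is contained in a member of $C_j$. So the pair $(i,j)$ determines the span of $C$.

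Let $\mathcal U$ be the finite set of spans, and let $\sigma\colon G\to\operatorname{Sym}(\mathcal U)$ be the action on it. Writing $\mathbf 1_k$ for the indicator function of $k$, define $\tau(g)\in\mathbb Z^{\mathcal U}$ by
$$\tau(g)_U=\sum_{k\in U}\bigl(\mathbf 1_k(go)-\mathbf 1_k(o)\bigr).$$
By (P1), the sum has finitely many nonzero terms, and
$$|\tau(g)_U|\le\operatorname{dist}(o,go). \tag{2}$$
Adding and subtracting $\mathbf 1_k(fo)$ gives $\tau(fg)_U=\tau(f)_U+\tau(g)_{f^{-1}U}$. Hence
$$\rho=(\tau,\sigma)\colon G\longrightarrow \mathbb Z^{\mathcal U}\rtimes\operatorname{Sym}(\mathcal U)$$
is a homomorphism. Put $N=\ker\rho$. Then $G/N$ is finitely generated and virtually abelian.

### Step 3. Only finitely many members of $\mathcal E$ cut the orbit $No$

We first claim that if $h\in\mathcal E$ and $gh\subsetneq h$, then $g\notin N$.

Let $U$ be the span of $\{g^nh\}$. Every $k\in U$ lies between two halfspaces skewered by $g$, so $g$ skewers $k$. By Lemma 1, $g^{d!}k\subseteq k$. Thus every term in the sum defining $\tau(g^{d!})_U$ is nonnegative. By (1), there is a largest halfspace $k=g^nh$ omitting $o$. Since $o\in g^{-1}k\subseteq g^{-d!}k$, its term equals 1. So $\tau(g^{d!})\neq0$, which proves the claim.

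Consequently an $N$-orbit in $\mathcal E$ meets each $C_i$ at most once, and is therefore finite.

Now write a given $C_i$ as $\{h_n\}_{n\in\mathbb Z}$, with $h_{n+1}\subsetneq h_n$. Since $Nh_0$ is finite, there is an integer $R\ge1$ such that $o$ is within distance $R$ of both $k$ and $k^*$, for all $k\in Nh_0$. Equivalently, every vertex of $No$ is within distance $R$ of both $h_0$ and $h_0^*$. By (P1), vertices in $h_R$ are farther than $R$ from $h_0^*$, and vertices outside $h_{-R}$ are farther than $R$ from $h_0$. Hence
$$No\subseteq h_{-R}\setminus h_R ,$$
so only finitely many members of $C_i$ cut $No$. This holds for each $i$, as required.

### Step 4. The orbit $No$ is bounded

Let $g\in N$. By (P1), it suffices to bound, independently of $g$, the number of halfspaces $h$ with $o\notin h$ and $go\in h$. There are three kinds.

- *$h\in\mathcal E$.* By Step 3, these lie in a fixed finite set.

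- *$Gh$ is finite.* Since $h$ cuts $Go$, it cuts $\{fo,fso\}$ for some $f\in G$ and $s\in S$. Thus $f^{-1}h$ cuts $F$. Only finitely many halfspaces cut $F$, so these $h$ lie in a fixed finite union of finite orbits.

- *$h\notin\mathcal E$ and $Gh$ is infinite.* Then $h$ cuts $F$ or $gF$. Otherwise $h\cap F=\varnothing$ and $g^{-1}h\supseteq F$, so Lemma 3 with $T=S$ shows that $Gh$ meets $\mathcal E$, contrary to Proposition 4. The number of these $h$ is therefore at most twice the number of halfspaces cutting $F$.

### Step 5. Conclusion

By Step 4 and (P3), the fixed set $Y$ of $N$ is a nonempty complete CAT(0) space. As $N$ is normal, $G/N$ acts on $Y$, and it does so by semisimple isometries.

This action is proper. If $g$ moves a given point of $Y$ by at most a given amount, then $\operatorname{dist}(o,go)$ is bounded. By (2), there are then only finitely many possibilities for $\rho(g)$.

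By (P4), $G/N$ preserves some $\mathbb E^n\subseteq Y$, and $n\le\dim X\le d$. This proves the Main Theorem. ∎

## 5. Two consequences

The first consequence gives the bound expected in [KS]. It also contains Theorem B of [GJN], which assumes in addition that the action is free and that $X$ has isolated flats and admits a geometric group action.

**Corollary 5.** *Let a finitely generated group $G$ act with finite point stabilizers on a CAT(0) cube complex of dimension at most $d$. Then $G$ is virtually abelian or $w(G)\ge2^{1/L}$.*

*Proof.* If $w(G)<2^{1/L}$, the second alternative of the Main Theorem holds, and $N$ is finite. Choose a finite-index subgroup $H\le G$ that centralizes $N$ and has abelian image in $G/N$. Commutators in $H$ lie in $N$ and are central in $H$, so $[x^{|N|},y]=[x,y]^{|N|}=1$ for all $x,y\in H$. Thus $H/Z(H)$ is a finitely generated abelian group of finite exponent, and so is finite. ∎

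The second consequence is proved in [GJN] for two generators in dimensions 2 and 3. Higher dimensions are left open there.

**Corollary 6.** *In the setting of the Main Theorem, if $G$ has no global fixed point, then $B_L$ contains a hyperbolic isometry.*

*Proof.* An element that skewers a halfspace has unbounded orbits, by Lemma 1 and (P1). Being semisimple, it is hyperbolic. If (∗) fails, then $uh\subsetneq h$ for some $u\in B_L$ and some $h$, and we are done. If (∗) holds, then $\mathcal E\ne\varnothing$, since otherwise $N=G$ would fix a point. So some element of $B_{2r}\subseteq B_L$ skewers a halfspace. ∎
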